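\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}

\title{On the Paulsen problem for families of projections with scalar sum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $n$ projections of rank $r$ in a real or complex space of
dimension $d$, whose sum is scalar up to a relative error $\eps$. Suppose
that $n\ne4$ and that some family with these parameters has exactly scalar
sum. We prove that such a family can be found within squared
Hilbert--Schmidt distance $C\eps nr$ of the given one, where $C$ is an
absolute constant. This order is optimal. For $n=4$, the case of the graph
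$\tilde D_4$, no dimension-free estimate exists. For $r=1$ we obtain the
optimal bound $C\eps d$ in the Paulsen problem. The proof applies Coxeter
functors to approximate solutions, and moves them to a region where a small
perturbation can be rescaled to an exact solution.
\end{abstract}
\maketitle

\section*{Introduction}
Let $\F$ be $\mathbb R$ or $\mathbb C$, and let $P=(P_1,\dots,P_n)$ be
orthogonal projections of rank $r$ in $\F^d$. We call $(d,r)$ the type of
$P$, and put $\lambda=nr/d$. The family is \emph{tight} (a tight fusion
frame) if $P_1+\dots+P_n=\lambda I$. A type is \emph{admissible} if it
contains a tight family; for the existence question see \cite{KRS,CFMWZ}.
Below, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the
non-normalized Hilbert--Schmidt norm.

Suppose that a family of admissible type satisfies only
\begin{equation}\label{near}
\|P_1+\dots+P_n-\lambda I\|\le\eps\lambda .
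\end{equation}
How far is it from a tight family of the same type?

For $r=1$ this is the Paulsen problem (see \cite{CC}). It is usually stated
for vectors of squared length close to $d/n$, and in that normalization
the squared distance can be of order $\eps d$ (see \cite{CC,KLLR}). The
first upper bounds \cite{BC,CFM} depended on $n$. Kwok, Lau, Lee and
Ramachandran \cite{KLLR} obtained $O(\eps d^{13/2})$, and Hamilton and
Moitra \cite{HM} obtained $O(\eps d^2)$. The order $\eps d$ was reached in
Ramachandran's thesis \cite{Ram} under additional restrictions on the
parameters. The argument of \cite{HM} was extended in \cite{CI} to
families of matrices with prescribed Hilbert--Schmidt norms. We know of no
earlier estimate for projections which is uniform in the rank and the
dimension.

In Section~3 we show that for $n\ne4$ condition \eqref{near} gives a tight
family $Q$ with
\[
\sum_{l=1}^n\|P_l-Q_l\|_2^2\le C\eps\,nr,
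\]
where $C$ does not depend on $n$, $r$, $d$ or $\eps$. Note that
$nr=\sum_l\|P_l\|_2^2$. We also show that the order in $\eps$ is optimal,
and that for $n=4$ the estimate fails even if $C\eps$ is replaced by an
arbitrary function tending to zero. The bound $C\eps d$ for vectors follows
as a corollary.

The plan of the proof comes from Ostrovskyi's paper \cite{Ost}. There,
families with scalar sum are simplified by iterating Coxeter functors, and
the iteration is governed by the position of $\lambda$ relative to the
invariant functionals of a star-shaped graph. For $n$ projections, the
functors \cite{KRS} act on the parameters by
\[
S\colon(d,r,\lambda)\mapsto(d,d-r,n-\lambda),\qquad
T\colon(d,r,\lambda)\mapsto\Bigl(nr-d,r,\frac{\lambda}{\lambda-1}\Bigr);
\]
in frame theory they are the spatial and Naimark complements \cite{CFMWZ}.
The values of the invariant functionals are the roots of
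\[
\frac1s+\frac sn=1 .
\]
We apply $S$ and $T$ to families which are only nearly tight. Unless the
roots coincide, that is, unless $n=4$, the errors made along the way form a
geometric progression. The iteration ends either at a trivial type or well
inside the interval between the two roots.

Inside this interval we have $1/\lambda+\lambda/n<1$. In Section~1 this
inequality is used to give any family an expansion property by a small
perturbation. In Section~2 the perturbed family is rescaled to a tight one.
These two sections allow unequal ranks and an error which is small only in
the Hilbert--Schmidt norm.

Perturbing first and rescaling afterwards is the strategy of
\cite{KLLR,HM,Ram}, and the rescaling is that of Kempf and Ness \cite{KN}.
Dimension counts were used to produce expanders from quivers in \cite{Rei}.
Detecting a moment map in high tensor powers is an idea from \cite{KW,FW}.
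We use it to get a subharmonic function which controls the cost of
rescaling.

\section{Expanding matrices}
In this section and the next one, $r_1,\dots,r_n$ are positive integers,
$R=\sum_l r_l$, $\lambda=R/d$, and
\begin{equation}\label{inside}
\frac1\lambda+\frac{\max_l r_l}{d}\le\theta<1 .
\end{equation}
In particular, $2\le d<R$. The letters $C$, $c$ denote positive constants
which depend only on $\theta$ and may change from line to line. Put
$\kappa=(1-\theta)/2$ and $\bar k=\min(k,d-k)$. A $d\times R$ matrix is
written as $Y=(Y_1,\dots,Y_n)$ with blocks of size $d\times r_l$. A
subspace of $\F^R$ is \emph{graded} if it has the form $L=\bigoplus_l L_l$
with $L_l\subset\F^{r_l}$. The projection onto a subspace $V$ is denoted
by $P_V$.

\begin{definition}
A matrix $Y$ is $b$-expanding if
\[
\|P_VYP_L\|_2\ge b\,(\lambda\bar k)^{1/2}
\]
for every $k=1,\dots,d-1$, every $V\subset\F^d$ of dimension $k$, and every
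graded $L$ with $\dim L\ge\lambda(d-k)-\kappa\lambda\bar k$.
\end{definition}

We need a covering estimate which does not depend on the size of the
coefficients of a polynomial map. It rests on Warren's theorem \cite{War},
in the following form \cite{Alo}: $M\ge m$ real polynomials of degree at
most $D$ in $m$ variables realize at most $(8eDM/m)^m$ sign vectors in
$\{-,0,+\}^M$.

\begin{lemma}\label{cover}
Let $1\le m\le N$, let $f\colon\mathbb R^m\to\mathbb R^N$ be polynomial of
degree at most two, and let $a>0$, $1/\sigma\in\mathbb N$. The set
$\{p:|p|\le a,\ |f(p)|\le a\}$ can be split into at most $C^N\sigma^{-m}$
parts, in each of which $|p-p'|\le\sigma a$ and
$|f(p)-f(p')|\le\sigma a$.
\end{lemma}

\begin{proof}
After rescaling, $a=\sqrt N$. The points $(p,f(p))$ lie in a ball of radius
$\sqrt{2N}$ in $\mathbb R^{m+N}$. By comparison of volumes, this ball meets
at most $C^N$ half-open unit lattice cubes. Divide one such cube into cubes
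of side $\sigma$. The small cube containing $(p,f(p))$ is determined by the
signs of $(m+N)/\sigma$ polynomials in $p$ of degree at most two. Hence at
most $(32eN/\sigma m)^m\le C^N\sigma^{-m}$ small cubes occur. Their
preimages are the required parts.
\end{proof}

\begin{theorem}\label{expand}
There are constants $K$ and $c_0\in(0,1)$, depending only on $\theta$, with
the following property. For every $d\times R$ matrix $X$ over $\F$ and
every $\eta>0$, there is a matrix $Z$ over $\F$ with $\|Z_l\|\le K$,
$l=1,\dots,n$, such that $X+z\eta Z$ is $c_0\eta$-expanding for all
$z\in[1,1+c_0]$.
\end{theorem}

\begin{proof}
Let the real coordinates of $Z$ be independent centered Gaussians of
variance $1/d$. The norm of an $a\times b$ standard Gaussian matrix exceeds
$C(\sqrt a+\sqrt b+s)$ with probability at most $2e^{-s^2}$
\cite[Theorem~4.4.5]{Ver}. So for a large absolute $K$, the event
\[
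\mathcal B=\bigl\{\|Z_l\|\le K\text{ for all }l,\quad
\|Z\|\le K\sqrt\lambda\bigr\}
\]
has probability at least $2^{-n}-2^{-R-1}\ge2^{-R-1}$. We shall find a
constant $\sigma$, with $1/\sigma\in\mathbb N$, such that $X+\eta Z$ is
$\sigma\eta$-expanding for some $Z\in\mathcal B$. The constants $C$ in this
proof do not depend on $\sigma$.

1. Fix $k$, and put
\[
t=\lceil\lambda(d-k)-\kappa\lambda\bar k\rceil,\qquad N=kt,\qquad
\rho=(\lambda\bar k)^{1/2}.
\]
Passing to a subspace of $L$, we may assume $\dim L=t$. We have
\begin{equation}\label{t}
(1-\kappa)\lambda(d-k)\le t\le2\lambda(d-k),\qquad
0\le R-t\le(1+\kappa)\lambda k,
\end{equation}
and therefore $N\ge d\rho^2/4\ge R/4$. On $\mathcal B$,
\begin{equation}\label{block}
\|P_VZP_L\|_2\le\min\bigl(K\sqrt{\lambda k},K\sqrt t\bigr)\le2K\rho .
\end{equation}

Fix also the numbers $t_l=\dim L_l$. There are at most $2^R\le16^N$ choices
for them. The pair $(V,L)$ now ranges over a product of Grassmannians whose
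dimension over $\F$ is $m=k(d-k)+\sum_lt_l(r_l-t_l)$. Since
$\sum_l t_l^2/r_l\ge t^2/R$, conditions \eqref{t} and \eqref{inside} give
\begin{equation}\label{count}
\frac mN\le\frac{d-k}{t}+\frac{R-t}{kR}\max_lr_l
\le\frac{\theta}{1-\kappa}=:\theta'<1 .
\end{equation}

2. The Grassmannian of $k$-planes in $\F^d$ is covered by $C^{k(d-k)}$
charts, each consisting of the graphs of contractions
$A\colon V_0\to V_0^\perp$ over a fixed plane $V_0$ (cf.\ \cite{Sza}).
Indeed, every plane is the image of the coordinate plane under
$\exp\left(\begin{smallmatrix}0&-G^*\\G&0\end{smallmatrix}\right)$ with
$\|G\|\le\pi/2$. This ball has a $1/4$-net of size $C^{k(d-k)}$ in the
operator norm. A change of $G$ by $1/4$ changes the projection by at most
$1/2$, and then one plane is the graph of a contraction over the other.

Thus at most $C^N$ products of charts cover all pairs $(V,L)$. Fix one of
them. Then $V$ and $L$ are the ranges of $J_A\colon v\mapsto v+Av$ and
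$J_B\colon v\mapsto v+Bv$, where $A$ and $B=\bigoplus B_l$ are
contractions. Use $p=(\sqrt\lambda A,B)\in\F^m$ as the coordinate, and put
$\Phi_Y(p)=J_A^*YJ_B\in\F^N$. Then
\[
|p|^2\le\lambda\bar k+\min(t,R-t)\le3\rho^2,\qquad
|\Phi_Y(p)|\le2\|P_VYP_L\|_2 .
\]
On $\mathcal B$ we also have
\[
|\Phi_Z(p)-\Phi_Z(p')|\le
\sqrt2K\bigl(\sqrt\lambda\|A-A'\|_2+\|B-B'\|_2\bigr)\le2K|p-p'| ,
\]
where the second term is estimated block by block.

3. Let $\beta=\dim_{\mathbb R}\F$. The map $f=\Phi_X/\eta$ is a real
polynomial map of degree at most two. Apply Lemma~\ref{cover} with
$a=(4K+2)\rho$, and choose a point of our chart in each part which meets
the chart. This gives at most $C^N\sigma^{-\beta m}$ points, which do not
depend on $Z$.

Suppose that $Z\in\mathcal B$ and
$\|P_V(X+\eta Z)P_L\|_2<\sigma\eta\rho$ at a point $p$ of the chart. Then
$|f(p)+\Phi_Z(p)|\le2\sigma\rho$, so $|f(p)|\le a$ by \eqref{block}. Hence
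one of the chosen points $p'$ satisfies
\begin{equation}\label{ball}
|f(p')+\Phi_Z(p')|\le C\sigma\rho .
\end{equation}
For fixed $p'$, the vector $\Phi_Z(p')$ is the sum of the block $\Phi_Z(0)$
of $Z$ and a vector independent of this block. So its density is at most
$d^{\beta N/2}$. Since $d\rho^2\le4N$, the probability of \eqref{ball} is
at most $(C\sigma)^{\beta N}$.

Sum over the points, the charts, the numbers $t_l$, and $k$. By
\eqref{count} and $N\ge R/4$, for a small constant $\sigma$ the probability
that $Z\in\mathcal B$ and $X+\eta Z$ is not $\sigma\eta$-expanding is at
most
\[
R\,(C\sigma^{1-\theta'})^{R/4}<2^{-R-1}.
\]
So a suitable $Z\in\mathcal B$ exists. By \eqref{block}, the theorem holds
with $c_0=\sigma/(2K+1)$.
\end{proof}

\section{Families between the invariant values}
For equal ranks, the left-hand side of \eqref{inside} is
$1/\lambda+\lambda/n$. The next theorem therefore applies to every
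$\lambda$ strictly between the values of the two invariant functionals.

\begin{theorem}\label{core}
Assume \eqref{inside}. Let $X_l\colon\F^{r_l}\to\F^d$ be isometries, and
put
\[
\nu=\sum_{l=1}^nX_lX_l^*-\lambda I,\qquad
\eps=\frac{\|\nu\|_2}{\lambda\sqrt d}.
\]
Then there are isometries $W_l\colon\F^{r_l}\to\F^d$ such that
$\sum_lW_lW_l^*=\lambda I$ and $\|X-W\|_2^2\le C\eps R$.
\end{theorem}

\begin{proof}
We may assume $\nu\ne0$. Put $\eta=\min(1,\sqrt\eps)$. For a complex
$d\times R$ matrix $Y$ and a traceless Hermitian $d\times d$ matrix $\xi$,
let
\[
F_Y(\xi)=\sum_{l=1}^n\log\det(Y_l^*e^\xi Y_l).
\]

1. We first bound $F_Y$ from below by a plurisubharmonic function of $Y$.
Let $v(Y)\in\bigotimes_l\bigwedge^{r_l}\mathbb C^d$ be the tensor product
of the exterior products of the columns of the $Y_l$. It is a holomorphic
polynomial in $Y$, and $\|v(X)\|=1$. Let $\pi_q$ be the action of
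$\mathfrak{sl}_d$ on the $q$-th tensor power of this space. Then
\[
\langle e^{\pi_q(\xi)}v(Y)^{\otimes q},v(Y)^{\otimes q}\rangle
=e^{qF_Y(\xi)},\qquad
\langle\pi_1(\xi)v(X),v(X)\rangle=\tr(\xi\nu).
\]
Consider the Casimir operator $\Omega_q=\sum_a\pi_q(h_a)^2$, where $(h_a)$
is an orthonormal basis of the traceless Hermitian matrices. It commutes
with $\pi_q$ and does not depend on the basis, so that
$\pi_q(\xi)^2\le\|\xi\|_2^2\,\Omega_q$. Since $\tr\nu=0$, for large $q$ we
have
\[
\langle\Omega_qv(X)^{\otimes q},v(X)^{\otimes q}\rangle
=q(q-1)\|\nu\|_2^2+q\langle\Omega_1v(X),v(X)\rangle\le2q^2\|\nu\|_2^2 .
\]
Fix such a $q$ with $q^{-1}\log2\le\eta^2R$. Let $\Pi$ be the spectral
projection of $\Omega_q$ for the interval $[0,4q^2\|\nu\|_2^2]$, and put
\[
\psi(Y)=q^{-1}\log\|\Pi\,v(Y)^{\otimes q}\|^2 .
\]
By Markov's inequality, $\psi(X)\ge-q^{-1}\log 2\ge-\eta^2R$. The range of
$\Pi$ reduces $\pi_q(\xi)$, whose norm on this range is at most
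$2q\|\nu\|_2\|\xi\|_2$. Thus, for all $Y$ and $\xi$,
\begin{equation}\label{minor}
F_Y(\xi)\ge\psi(Y)-2\|\nu\|_2\|\xi\|_2 .
\end{equation}
In particular, $\psi(Y)\le F_Y(0)\le\|Y\|_2^2-R$, because $\log x\le x-1$.

2. Take $Z$ from Theorem~\ref{expand}; note that $\|Z\|_2^2\le K^2R$. The
function
\[
g(z)=\psi(X+z\eta Z)-2\eta\operatorname{Re}(z\tr X^*Z),\qquad
z\in\mathbb C,
\]
is subharmonic, $g(0)\ge-\eta^2R$, and $g(z)\le|z|^2\eta^2\|Z\|_2^2$. Hence
$g\le M:=9K^2\eta^2R$ for $|z|\le3$. Let $\omega>0$ be the harmonic measure
at $0$ of the slit $[1,1+c_0]$ in the disc $|z|<3$. It depends only on
$\theta$. By the maximum principle,
\[
g(0)\le(1-\omega)M+\omega\max_{[1,1+c_0]}g .
\]
So $g(z)\ge-C\eta^2R$ for some $z\in[1,1+c_0]$. From now on, $Y=X+z\eta Z$
for this $z$. The matrix $Y$ has entries in $\F$, is $c_0\eta$-expanding,
and
\begin{equation}\label{Y}
\|Y-X\|_2^2\le C\eta^2R,\qquad \|Y\|_2^2-R-\psi(Y)\le C\eta^2R .
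\end{equation}
All $Y_l$ are injective, since $\psi(Y)>-\infty$.

3. We claim that $F_Y$ attains its minimum on the traceless self-adjoint
matrices over $\F$. Let $\xi\ne0$ be such a matrix, with eigenvalues
$\xi_1\ge\dots\ge\xi_d$, and let $V_k$ be spanned by the first $k$
eigenvectors. By the Cauchy--Binet formula, $F_Y(s\xi)$ is convex in $s$,
and its slope at $+\infty$ equals
\[
\sum_{k=1}^{d-1}(\xi_k-\xi_{k+1})
\Bigl(\sum_l\rank P_{V_k}Y_l-\lambda k\Bigr).
\]
As $Y$ is expanding, $\bigoplus_l\ker P_{V_k}Y_l$ has dimension less than
$\lambda(d-k)$, so the slope is positive. Convexity along rays and
compactness of the unit sphere give $F_Y>F_Y(0)$ outside some ball. This
proves the claim.

Let $\xi$ now be a point of minimum, and put
\[
\zeta_l=\log(Y_l^*e^\xi Y_l),\qquad W_l=e^{\xi/2}Y_le^{-\zeta_l/2}.
\]
The $W_l$ are isometries. Replacing $e^\xi$ by $e^{\xi/2}e^{sh}e^{\xi/2}$
and differentiating at $s=0$, we get $\tr(hWW^*)=0$ for all traceless
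self-adjoint $h$. Hence $WW^*=\lambda I$.

Write $Y=(y_{ab})$ and $W=(w_{ab})$ in orthonormal eigenbases of $\xi$ and
of the $\zeta_l$, and let $\gamma_1,\dots,\gamma_R$ be the eigenvalues of
$\bigoplus\zeta_l$. Then $w_{ab}=e^{u_{ab}/2}y_{ab}$, where
$u_{ab}=\xi_a-\gamma_b$. The matrix $(|w_{ab}|^2)$ has row sums $\lambda$
and column sums $1$. Therefore
$\sum|w_{ab}|^2u_{ab}=-\sum\gamma_b=-F_Y(\xi)$, and
\begin{equation}\label{D}
D:=\|Y\|_2^2-R-F_Y(\xi)=\sum_{a,b}|w_{ab}|^2(e^{-u_{ab}}-1+u_{ab})
\ge\|Y-W\|_2^2 .
\end{equation}
Here we used $e^{-u}-1+u\ge(e^{-u/2}-1)^2$.

If $\eps\ge1$, the trivial bound $\|X-W\|_2^2\le4R$ finishes the proof. So
let $\eps=\eta^2<1$, and put $\tau=D/(\eps R)$. From \eqref{minor} and
\eqref{Y},
\begin{equation}\label{tau}
\tau\le C+2\|\xi\|_2/\sqrt d .
\end{equation}

4. It remains to bound $\xi$ in terms of $\tau$. Let $1\le k<i\le d$ satisfy
$i-1-k\le\kappa\bar k/2$, and put $\Delta=\xi_k-\xi_i$. Let $L$ be the
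graded subspace spanned by the basis vectors with
$\gamma_b\le(\xi_k+\xi_i)/2$.

Suppose first that $\dim L\ge\lambda(d-k)-\kappa\lambda\bar k$. The entries
of $Y$ in the first $k$ rows and in the columns belonging to $L$ have sum
of squared moduli at least $c_0^2\eps\lambda\bar k$. For these entries
$u_{ab}\ge\Delta/2$, so $|w_{ab}-y_{ab}|\ge(e^{\Delta/4}-1)|y_{ab}|$.

Otherwise, more than $\lambda k+\kappa\lambda\bar k$ columns lie outside
$L$. The sum of $|w_{ab}|^2$ over the first $i-1$ rows is at most
$\lambda k+\kappa\lambda\bar k/2$. So its sum over $a\ge i$ and the columns
outside $L$ is at least $\kappa\lambda\bar k/2$. For these entries
$u_{ab}\le-\Delta/2$, so $|w_{ab}-y_{ab}|\ge(e^{\Delta/4}-1)|w_{ab}|$.

In both cases \eqref{D} gives
$c\eps\lambda\bar k(e^{\Delta/4}-1)^2\le D$. As $d/\bar k\ge2$, it follows
that
\begin{equation}\label{gap}
\xi_k-\xi_i\le4\log\Bigl(1+C\sqrt{\tau d/\bar k}\Bigr)
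\le C\log(2+\tau)\log(d/\bar k).
\end{equation}

Let $j_0=\lceil d/2\rceil$. Starting from an index $j<j_0$, move repeatedly
from $k$ to $i=\min(j_0,k+1+\lfloor\kappa k/2\rfloor)$. We reach $j_0$ in
at most $C\log(d/j)$ moves, and $\bar k\ge j$ in each of them. For $j>j_0$
write $j^*=d+1-j$, and move from $i$ to
$k=\max(j_0,i-1-\lfloor\kappa i^*/2\rfloor)$. We reach $j_0$ in at most
$C\log(d/j^*)$ moves, and $\bar k\ge i^*\ge j^*$ in each of them. By
\eqref{gap},
\[
|\xi_j-\xi_{j_0}|\le C\log(2+\tau)\,\log^2\frac d{\min(j,j^*)} .
\]
Since $\sum_{j\le d}\log^4(d/j)\le24d$ and $\tr\xi=0$, we obtain
\[
\|\xi\|_2\le\|\xi-\xi_{j_0}I\|_2\le C\sqrt d\,\log(2+\tau).
\]
Now \eqref{tau} gives $\tau\le C+C\log(2+\tau)$, whence $\tau\le C$. The
theorem follows from \eqref{Y} and \eqref{D}.
\end{proof}

\section{Nearly tight families}
We return to families of equal ranks. For subspaces $E$, $F$ of the same
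dimension, with principal angles $\varphi_j$, put
\[
\angle(E,F)=\min\|U-V\|_2=\Bigl(\sum_j(2-2\cos\varphi_j)\Bigr)^{1/2}.
\]
The minimum is taken over isometries $U$, $V$ from a fixed space onto $E$
and $F$, and $U$ may be prescribed. Orthogonal complements have the same
non-zero principal angles, so
\begin{equation}\label{angle}
\angle(E,F)=\angle(E^\perp,F^\perp),\qquad
\tfrac12\|P_E-P_F\|_2^2\le\angle(E,F)^2\le2\dim E .
\end{equation}
We use the same notation for the corresponding projections.

For a family $P$ of admissible type, with sum $\Sigma=\sum_lP_l$, define
its mass, its error, and its distance to the tight families $Q$ by
\[
m=nrd,\qquad e(P)=d^2\|\Sigma-\lambda I\|,\qquad
\delta(P)^2=d\,\min_Q\sum_l\angle(P_l,Q_l)^2 .
\]
Condition \eqref{near} means $e(P)\le\eps m$, and our aim is the inequality
$\delta^2\le Ce$.

We extend the Coxeter functors to families which are not tight. Put
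$SP=(I-P_l)_l$. To define $TP$, assume that the spectrum of $\Sigma$ lies
in $[\alpha,\beta]$ with $\alpha>1$, and let $d'=nr-d$,
$\lambda'=nr/d'$. Write $P_l=X_lX_l^*$ with isometries $X_l$, and put
$U=\Sigma^{-1/2}X$. The rows of $U$ are orthonormal. Complete them to a
unitary $nr\times nr$ matrix by a $d'\times nr$ matrix $U'$. Then
\[
U_l'^*U_l'=I-G_l,\qquad G_l=X_l^*\Sigma^{-1}X_l,\qquad
\beta^{-1}I\le G_l\le\alpha^{-1}I .
\]
So $X_l'=U_l'(I-G_l)^{-1/2}$ are isometries, and we set
$TP=(X_l'X_l'^*)_l$. Since $\sum_lX_l'(I-G_l)X_l'^*=I$, the sum $\Sigma'$
of this family satisfies
\begin{equation}\label{spec}
\frac\beta{\beta-1}I\le\Sigma'\le\frac\alpha{\alpha-1}I .
\end{equation}
For tight $P$ we have $U=X/\sqrt\lambda$ and $U'=X'/\sqrt{\lambda'}$, so
the construction is symmetric. Thus $S$ and $T$ give bijections between the
unitary equivalence classes of tight families of the corresponding types.
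In particular, they preserve admissibility.

\begin{lemma}\label{step}
Let $P$ have admissible type, and put $e=e(P)$, $m'=(\lambda-1)m$.

{\rm(a)} $e(SP)=e$ and $\delta(SP)=\delta(P)$.

{\rm(b)} If $1\le\lambda<2$, then $\delta(P)\le\sqrt{2e}+\sqrt{2m'}$.

{\rm(c)} If $1<\lambda<2$ and $e\le m'/4$, then $TP$ is defined, has mass
$m'$, and
\[
e(TP)\le\frac e{1-2e/m'},\qquad
\delta(P)\le\delta(TP)+\frac{3e}{\sqrt{m'}} .
\]
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{angle}. For $\lambda\ge1$ we can write
$X=\Sigma^{1/2}U$ with $UU^*=I$. Since
$|\sqrt x-\sqrt\lambda|\le|x-\lambda|/\sqrt\lambda$, we have
\begin{equation}\label{root}
\|\sqrt d\,X-\sqrt{nr}\,U\|_2\le e/\sqrt m .
\end{equation}
Tight families are given by matrices $V$ with $VV^*=I$ and
$V_l^*V_l=\lambda^{-1}I$. For any such $V$,
\begin{equation}\label{toV}
\delta(P)\le\|\sqrt d\,X-\sqrt{nr}\,V\|_2
\le e/\sqrt m+\sqrt{nr}\,\|U-V\|_2 .
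\end{equation}

(b) If $e\ge m$, then $\delta(P)^2\le2m\le2e$. Otherwise
$e/\sqrt m\le\sqrt e$. Take any $V$ as above. The ranges of $U^*$ and $V^*$
have codimension $nr-d$. By \eqref{angle}, after multiplying $V$ on the
left by a unitary matrix we have $nr\|U-V\|_2^2\le2m'$. Now use
\eqref{toV}.

(c) Put $\alpha=\lambda-e/d^2$ and $\beta=\lambda+e/d^2$. As $dd'>m'/2$, we
have
\[
\alpha-1\ge\frac{d'}d\Bigl(1-\frac{2e}{m'}\Bigr)>0 .
\]
Thus $TP$ is defined. The estimate of $e(TP)$ follows from \eqref{spec} and
the identity $x/(x-1)-\lambda'=(\lambda-x)/((x-1)(\lambda-1))$.

Next, $e/m\le1/4$ gives $\|G_l-\lambda^{-1}I\|\le2e/(m\lambda)$. Hence
$\|\lambda'(I-G_l)-I\|\le2e/m'$, and
\begin{equation}\label{leaf}
\|\sqrt{nr}\,U'-\sqrt{d'}X'\|_2\le2e/\sqrt{m'} .
\end{equation}
Choose $V'$ with $V'V'^*=I$, $V_l'^*V_l'=I/\lambda'$ and
$\|\sqrt{d'}X'-\sqrt{nr}\,V'\|_2=\delta(TP)$. By \eqref{angle}, $V'$ can be
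completed to a unitary matrix by a $d\times nr$ matrix $V$ with
$\|U-V\|_2\le\|U'-V'\|_2$. Then
$V_l^*V_l=(1-1/\lambda')I=\lambda^{-1}I$. It remains to combine \eqref{toV}
with \eqref{leaf} and $m'<m$.
\end{proof}

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let
$n\ne4$, and let $P$ be a family of $n$ projections of admissible type
$(d,r)$ which satisfies \eqref{near}. Then there is a tight family $Q$ of
the same type such that
\[
\sum_{l=1}^n\|P_l-Q_l\|_2^2\le2\sum_{l=1}^n\angle(P_l,Q_l)^2\le C\eps\,nr .
\]
\end{theorem}

\begin{proof}
1. We first reduce the type. If $\lambda>n/2$, apply $S$. If
$\lambda\le n/2$ and $1<\lambda<2$, apply $T$. Each step decreases the
mass, which is a non-negative integer, so the process stops. There are no
admissible types with $0<\lambda<1$. Hence the last type has $\lambda=0$,
or $\lambda=1$, or $2\le\lambda\le n/2$. In the third case $n\ge5$, and by
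convexity
\[
\frac1\lambda+\frac\lambda n\le\frac12+\frac2n\le\frac9{10}.
\]
All families of the last type satisfy $\delta^2\le Ce$. This is trivial
for $\lambda=0$, follows from Lemma~\ref{step}(b) for $\lambda=1$, and
follows from Theorem~\ref{core} with $\theta=9/10$ in the third case.

2. Let $m_1>\dots>m_J$ be the masses just after the applications of $T$. An
application of $T$ multiplies the mass by $\lambda-1$. We claim that this
factor is at most $1/2$, except possibly at the last application. For
$n\le3$ this follows from $\lambda\le n/2$. For $n\ge5$, a further
application of $T$ requires $n-\lambda/(\lambda-1)<2$, that is,
$\lambda-1<1/(n-3)$. Consequently, for $1\le p\le J$,
\begin{equation}\label{geom}
\sum_{j\le p}\frac1{m_j}\le\frac3{m_p},\qquad
\sum_{j\le p}\frac1{\sqrt{m_j}}\le\frac5{\sqrt{m_p}} .
\end{equation}

3. We may assume $e=e(P)>0$. Let $p$ be the number of indices $j$ with
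$m_j\ge12e$. Apply the same sequence of functors to $P$. Stop just before
the $(p+1)$-st application of $T$, or at the last type if $p=J$. By
induction on $j\le p$, Lemma~\ref{step} and \eqref{geom} show that the
error after the $j$-th application of $T$ is at most
\[
\Bigl(\frac1e-\sum_{i\le j}\frac2{m_i}\Bigr)^{-1}\le2e .
\]
The hypothesis of Lemma~\ref{step}(c) holds each time, because
$2e\le m_j/4$. By the same lemma and \eqref{geom}, the resulting family
$\tilde P$ satisfies
\[
e(\tilde P)\le2e,\qquad
\delta(P)\le\delta(\tilde P)+\sum_{j\le p}\frac{6e}{\sqrt{m_j}}
\le\delta(\tilde P)+9\sqrt e .
\]
If $p=J$, then $\delta(\tilde P)^2\le Ce$ by step~1. If $p<J$, the same
bound follows from Lemma~\ref{step}(b), as $m_{p+1}<12e$. Thus
$\delta(P)^2\le Ce\le C\eps nrd$, which is the assertion.
\end{proof}

Neither the order of the estimate nor the condition $n\ne4$ can be
improved.

\begin{theorem}\label{sharp}
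{\rm(a)} Let $n=8$. For all $r\ge1$ and $0<\eps<1$, some family $P$ of the
admissible type $(2r,r)$ satisfies \eqref{near} and has
$\sum_l\|P_l-Q_l\|_2^2\ge\frac12\eps(1-\eps)nr$ for every tight $Q$ of
this type.

{\rm(b)} Let $n=4$. For every even $r\ge2$, the type $(d,r)=(2r+1,r)$ is
admissible. Some family $P$ of this type satisfies \eqref{near} with
$\eps=2/d$ and has $\sum_l\|P_l-Q_l\|_2^2\ge r/48$ for every tight $Q$ of
this type.
\end{theorem}

\begin{proof}
(a) In $\F^2$ take the projection onto $(1,0)$ four times, and then the
projections onto $(\pm\sqrt\eps,\sqrt{1-\eps})$ twice each. Tensor them
with $I_r$. The sum has eigenvalues $4(1\pm\eps)$; in particular, $\eps=0$
gives a tight family. Define the spread of four matrices as their
Hilbert--Schmidt distance from the space of constant quadruples. For
projections of rank $r$ with sum $A$, its square is $4r-\|A\|_2^2/4$. Since
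$d=2r$, we have $\|A\|_2=\|4I-A\|_2$, so the two halves of a tight family
have equal spreads. For $P$ the spreads are $0$ and
$\sqrt{8r\eps(1-\eps)}$. The spread is $1$-Lipschitz, and (a) follows.

(b) The functors relate the types
$(2r+1,r)\leftrightarrow(2r-1,r)\leftrightarrow(2r-1,r-1)$. This chain ends
at $(1,0)$. Hence a tight family of type $(2r+1,r)$ exists for each $r$ and
is unique up to unitary equivalence.

Let $r=2s$, let $P^0$ be tight of type $(2s+1,s)$, and let $E$ be a
projection of rank $s$ in $\F^{2s}$. Both families
\[
P^0\oplus(E,E,I-E,I-E),\qquad P^0\oplus(E,I-E,E,I-E)
\]
have sums with eigenvalues $2-2/(2s+1)$ and $2$. These lie within $2/d$ of
$\lambda=2-2/d$. The two values of $\|P_1-P_2\|_2$ are $\sqrt a$ and
$\sqrt{a+2s}$, where $a\le2s$, so they differ by at least
$(2-\sqrt2)\sqrt s$. But $\|Q_1-Q_2\|_2$ is the same for all tight $Q$.
Therefore one of the two families has
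$\|P_1-Q_1\|_2+\|P_2-Q_2\|_2\ge(1-1/\sqrt2)\sqrt s$ for every tight $Q$.
This gives (b).
\end{proof}

For $r=1$, Theorem~\ref{main} gives the Paulsen bound in its usual form.
The omitted value $n=4$ forces $d\le4$, where $\eps d$ and $\eps d^2$ have
the same order.

\begin{corollary}
Let $n\ne4$ and $0<\eps\le1/2$. Suppose that $v_1,\dots,v_n\in\F^d$ satisfy
\[
\Bigl\|\sum_lv_lv_l^*-I\Bigr\|\le\eps,\qquad
\Bigl|\,\|v_l\|^2-\frac dn\Bigr|\le\eps\frac dn,\quad l=1,\dots,n.
\]
Then there are $w_l\in\F^d$ with $\sum_lw_lw_l^*=I$ and $\|w_l\|^2=d/n$,
such that $\sum_l\|v_l-w_l\|^2\le C\eps d$ for an absolute constant $C$.
\end{corollary}

\begin{proof}
The vectors span $\F^d$, so $n\ge d$. By the Schur--Horn theorem there is
an $n\times n$ projection of rank $d$ with constant diagonal, so the type
$(d,1)$ is admissible. The projections onto the vectors $x_l=v_l/\|v_l\|$
satisfy \eqref{near} with $4\eps$ in place of $\eps$. Theorem~\ref{main}
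gives unit vectors $y_l$ with $\sum_ly_ly_l^*=(n/d)I$ and
$\sum_l\|x_l-y_l\|^2\le C\eps n$. Take $w_l=\sqrt{d/n}\,y_l$, and note that
$\sum_l\|v_l-\sqrt{d/n}\,x_l\|^2\le\eps^2d$.
\end{proof}

\end{document}
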